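\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\partial\Omega}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}

\title{H\"older stability of thermoacoustic tomography with trapped rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study thermoacoustic tomography in dimension $n\ge2$ with a sound speed that may jump across smooth interfaces. For piecewise $C^\infty$ speeds, trapped rays, such as those totally reflected by the skull, destroy H\"older stability. We show that this changes when the speed has a large but finite order of smoothness $s$. Assume that each point lies on one suitable escaping ray. Then for almost every speed, with respect to a Gaussian measure, the whole source is recovered from data on a finite time interval with a loss of $s-1/2$ derivatives. The loss is optimal. We also obtain boundary observability in finite time without the geometric control condition.
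\end{abstract}

\maketitle

\section{Introduction}

In thermoacoustic and photoacoustic tomography, a short electromagnetic pulse creates a pressure $f$ inside the body, and the resulting sound is recorded on the surface. This paper concerns the stability of the recovery of $f$ when many of the rays never reach the surface, as happens in brain imaging.

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded smooth domain, and let $\Gamma\subset\Omega$ be a smooth closed hypersurface, possibly empty or disconnected. Denote the components of $\Omega\setminus\Gamma$ by $\Omega_i$. The speed $c>0$ is regular on each $\bar\Omega_i$, jumps at every point of $\Gamma$, and equals $1$ outside $\Omega$. It may also jump at $\bo$. The pressure solves
\begin{equation}\label{wave}
(\partial_t^2-c^2\Delta)u=0\quad\text{in }\R\times\R^n,\qquad u|_{t=0}=f,\quad u_t|_{t=0}=0,
\end{equation}
with $u$ and $\nabla u$ continuous across the interfaces. The data are $\Lambda f=u|_{\R\times\bo}$, known for $0<t<T$.

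Stefanov and Uhlmann gave a Lipschitz stable inversion for smooth speeds \cite{SU1}, and then for this model \cite{SU2}, under the condition that every singularity of $f$ reaches $\bo$. The skull violates that condition. For a spherical brain, with the speed doubling in the bone, \cite{SU2} applies only to sources in the concentric ball of half the radius. The cortex is left out, because the rays nearly tangent to it are totally reflected.

For $C^\infty$ speeds, trapped rays exclude stability in any pair of Sobolev norms, and H\"older stability as well \cite{SU3,N}; see \cite{PV} for the resonances created by total reflection. What remains is logarithmic stability. It was proved in finite time in \cite{LL,BKL}, and across an interface by Filippas \cite{F}; see also \cite{Be}. The same alternative appears in control theory, where the geometric control condition characterizes observability \cite{BLR,BG}. Results for rough coefficients keep a geometric control or multiplier condition \cite{BDL,EIMO}, or show that roughness causes additional losses \cite{CZ,FZ}.

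We prove that finite smoothness typically removes the obstruction. Instead of asking that all rays through a point escape, we ask this of one ray, in a sense made precise below. Then almost every speed of smoothness $s$ satisfies
\[
\|f\|_{L^2}\le C\|\Lambda f\|_{H^{s-1/2}(0,T;L^2(\bo))}
\]
for some finite $T$. There is no restriction on the wave front set of $f$, and its support may contain the brain and the skull. We know of no published estimate of this type in the presence of an open set of trapped rays.

The mechanism is scattering. Such a speed has Fourier modes at every wavelength. At frequency $\lambda$ they deflect a part of a trapped wave, of relative amplitude $\lambda^{1/2-s}$, into escaping directions. The use of scatterers to enlarge the aperture is known to experimentalists \cite{WTL,DB}. The mathematical problem is to exclude cancellations, for all waves at once and in bounded time. We test the wave on rays that both enter and leave $\Omega$, since on those the much stronger unscattered wave drops out. The scattered amplitudes then form a Gaussian matrix with strongly dependent entries. We bound its smallest singular value using the theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. That theorem has no logarithm in its main term, and this keeps $T$ bounded. Results in a related spirit are the singular value bounds of Sj\"ostrand for random perturbations \cite{Sj}, and the resolvent bounds for most frequencies in \cite{LSW}.

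\section{Main result}

Choose units so that $\bar\Omega\subset(-1,1)^n$, and let $\T=\R^n/2\pi\mathbf Z^n$. The functions $e_k=(2\pi)^{-n/2}(\cos k\cdot x+\sin k\cdot x)$, $k\in\mathbf Z^n$, form a real orthonormal basis of $L^2(\T)$. Fix a background speed $c_0$ as above, $C^\infty$ on each $\bar\Omega_i$. In $\Omega$ we set
\begin{equation}\label{model}
c=c_0e^{-\zeta/2},\qquad \zeta=\sum_k\sigma_kg_ke_k,\qquad \sigma_k\asymp(1+|k|)^{-s-n/2},
\end{equation}
where the $g_k$ are independent standard real Gaussian variables. Almost surely $\zeta\in C^{s'}$ for every $s'<s$. The amplitude of $\zeta$ may be as small as we wish.

Geodesics are those of $c^{-2}dx^2$, with unit speed. A \emph{chord} of $\Omega_i$ is a geodesic segment in $\bar\Omega_i$ that meets $\partial\Omega_i$ only at its two endpoints, and transversally. An endpoint $p$ of a chord is \emph{open} in the following two cases:
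\begin{itemize}
\item $p\in\bo$;
\item $p\in\Gamma$, the tangential momentum $\xi'$ of the chord at $p$ satisfies $c|\xi'|<1$ for the speed on the other side, and the two geodesics on that side with tangential momentum $\xi'$ at $p$ extend to chords whose other endpoints are open.
\end{itemize}
The recursion is required to terminate. A chord with two open endpoints, together with all the chords used in the recursion, is a \emph{tree}. The first chord is its \emph{root}. Our geometric assumption is
\begin{equation}\label{H}
\parbox{.85\textwidth}{for each $i$ and each $x\in\bar\Omega_i$, there is a tree whose root is a chord of $\Omega_i$ passing through $x$ exactly once, and in which no other chord of $\Omega_i$ passes through $x$.}
\end{equation}
This condition is stable under small smooth perturbations of $\Gamma$ and small $C^2$ perturbations of the speed. In particular, if it holds for $c_0$, it holds for $c$ with positive probability, and this probability tends to $1$ as the amplitude of $\zeta$ tends to $0$.

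\medskip
\textbf{Example 1.} If $\Gamma=\emptyset$, then \eqref{H} says that through each point passes, once, some geodesic that exits transversally in both directions. The other geodesics through that point may be trapped.

\medskip
\textbf{Example 2.} Let $\Omega$ be a ball, let $\Gamma$ consist of concentric spheres, and let $c_0$ be any radial speed. The radial chord through $x$ is the root of a tree lying on a diameter, and \eqref{H} holds. This includes both examples in \cite{SU2}, with any contrast, and their small perturbations.

\medskip
Let $A=-c^2\Delta$ on $L^2(\R^n,c^{-2}dx)$, and let $\cH^r$ be the space with norm $\|(1+A)^{r/2}f\|$. Thus $\cH^0=L^2$ and $\cH^1=H^1$. Define $\cH_D^r$ in the same way from the Dirichlet realization in $\Omega$.

\begin{theorem}\label{T1}
There is $s_0=s_0(n)$ such that the following holds for $s\ge s_0$. For almost every $\zeta$ for which $c$ satisfies \eqref{H}, there is $T>0$ such that for every compact $\cK\subset\Omega$ and every $r\ge1/2-s$,
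\begin{equation}\label{main}
\|f\|_{\cH^r}\le C\|\Lambda f\|_{H^{r+s-1/2}(0,T;L^2(\bo))},\qquad f\in L^2(\cK).
\end{equation}
In particular, for $f\in H^1$ supported in $\cK$,
\begin{equation}\label{holder}
\|f\|_{L^2}\le C\|\Lambda f\|^{\theta}_{L^2((0,T)\times\bo)}\|f\|_{H^1}^{1-\theta},\qquad\theta=\frac2{2s+1}.
\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumptions, almost surely there are $T$ and $C$ such that every finite energy solution of the wave equation in $\R\times\Omega$ with $u|_{\bo}=0$ satisfies
\[
\|u(0)\|_{\cH_D^{3/2-s}}+\|u_t(0)\|_{\cH_D^{1/2-s}}\le C\|\partial_\nu u\|_{L^2((0,T)\times\bo)}.
\]
\end{theorem}

By duality, all data in $\cH_D^{s-1/2}\times\cH_D^{s-3/2}$ can then be driven to rest in time $T$ by a boundary control in $L^2$. The loss in these theorems cannot be reduced.

\begin{theorem}\label{T3}
Let $s\ge s_0$. Almost surely the following holds. Suppose that a complete geodesic of $c$ stays in a compact subset of the interior of a compact set $\cK\subset\Omega\setminus\Gamma$. Let $T>0$ and $r>3/2-s$. Then the estimate of Theorem~\ref{T2} fails if $\cH_D^{3/2-s}$ is replaced by $\cH^r_D$. If in addition $c\ne1$ everywhere on $\bo$, there is no estimate $\|f\|_{\cH^r}\le C\|\Lambda f\|_{H^1(0,T;L^2(\bo))}$ on $L^2(\cK)$.
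\end{theorem}

\begin{remark}
As in \cite{SU2}, the speed is assumed known, here including its fine structure. The constants $T$ and $C$ depend on its realization. We have not computed $s_0$ or the optimal $T$. We do not know whether some H\"older estimate survives without \eqref{H}.
\end{remark}

\section{Preliminaries}

\subsection{Conventions}
Write $\rho=c^{-2}=\rho_0e^\zeta$, and extend each $\rho_0|_{\Omega_i}$ smoothly past $\partial\Omega_i$. We will use several classical constructions: parametrices, Gaussian beams, and microlocal energy estimates. Each is needed only to an order that depends on $n$. To that order it involves at most $k_0=k_0(n)$ derivatives of the speed, and its constants are locally uniform in $\zeta\in C^{k_0}(\T)$. We identify speeds with points of that separable space, and neighborhoods refer to its topology. The number $s_0$ is taken large compared with $k_0$ and $n$.

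The frequency $\lambda$ runs through the sequence $\lambda_\ell=\ell^{20/19}$, and
\[
h=1/\lambda,\qquad W=\lambda^{1/20},\qquad D=i\partial_t.
\]
Given a small $\eps>0$, let $\zeta^\flat$, $\zeta^m$, $\zeta^\sharp$ be the parts of the series \eqref{model} with
\[
|k|\le\lambda^{3/4},\qquad\lambda^{3/4}<|k|\le\eps\lambda,\qquad\eps\lambda<|k|\le\lambda^2,
\]
respectively. They are independent. Put $\rho^\flat=\rho_0e^{\zeta^\flat}$. Almost surely $\zeta\in H^{s-1/4}$. By the Sobolev embedding, $\zeta\in C^{s-n}$, $\zeta^\flat\to\zeta$ in $C^{k_0}$, and, in $L^\infty$,
\begin{equation}\label{split}
\zeta^m=O(h^{2s/3}),\qquad\zeta^\sharp=O(h^{s-n}),\qquad\rho-\rho^\flat=\rho^\flat(\zeta^m+\zeta^\sharp)+O(h^{4s/3}).
\end{equation}
By Bernstein's inequality, in each $\Omega_i$,
\begin{equation}\label{bern}
|\partial^\alpha\rho^\flat|\le C_\alpha\lambda^{\frac34\max(|\alpha|-k_0,\,0)}.
\end{equation}

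\subsection{Returning rays}
A \emph{path} is a broken geodesic that is reflected at $\bo$, and either reflected or transmitted at each collision with $\Gamma$. Call $(x,\xi)\in S^*(\Omega\setminus\Gamma)$ \emph{$T$-regular} if its paths over $[0,T]$ have finitely many collisions in total, all transversal and none at the critical angle. Call it \emph{$T$-simple} if, in addition, none of them returns to $x$ at a time in $(0,T]$. Both conditions are open in $(\zeta,x,\xi)$.

\begin{lemma}\label{Lrays}
For almost every $\zeta$ and every $T$, almost every $(x,\xi)$ is $T$-simple.
\end{lemma}

\begin{proof}
Fix $\zeta$ first. There are countably many itineraries. Along each of them the flow is a local diffeomorphism as long as the collisions are transversal and not critical. Hence the initial points leading to a tangential or critical collision form a null set.

If there are infinitely many collisions, by K\"onig's lemma a single path has infinitely many. Its segments become short, hence nearly tangential. By Snell's law and the jump of $c$, two consecutive nearly tangential segments lie on the same side of $\Gamma$. So the path ends as an ordinary billiard trajectory in one $\Omega_i$, with infinitely many reflections and finite length. The billiard map preserves a finite measure, so such trajectories form a null set by Poincar\'e recurrence. Thus almost every point is $T$-regular.

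Consider a path from a regular point up to its first return to $x$. Suppose that it returns with direction $-\xi$. Following its itinerary and then reversing the momentum defines a local $C^1$ anti-symplectic map of a cross-section, and the ray gives a fixed point of that map. At a density point of the set of fixed points the differential would be the identity, which is impossible. So these returns form a null set, for each $\zeta$.

Otherwise, a short piece of the path just before the return is traversed only once. Take $\varphi$ supported near that piece, vanishing on it, and with a normal derivative of one sign, not identically zero. By the Jacobi equation, replacing $\zeta$ by $\zeta+\theta\varphi$ moves the endpoint transversally to the path, to first order in $\theta$. This remains true when $\varphi$ is replaced by a nearby trigonometric polynomial, and for nearby $(\zeta,x,\xi)$. The endpoint is therefore an immersion as a function of $(\theta,t)$. So, locally and for fixed $(x,\xi)$, the return occurs only for a discrete set of $\theta$. The conditional measures of $\zeta$ on lines parallel to a trigonometric polynomial are absolutely continuous. A countable covering and Fubini's theorem finish the proof.
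\end{proof}

\subsection{Pointwise spectral bounds}
For a given speed, let $\phi_j$ be real Dirichlet eigenfunctions, $-\Delta\phi_j=\mu_j^2\rho\phi_j$, orthonormal in $L^2(\Omega,\rho\,dx)$. In this subsection $A$ is the Dirichlet realization. The first lemma adapts the multiplier argument of Perthame and Vega \cite{PeV}.

\begin{lemma}\label{Lweyl}
Locally uniformly in the speed,
\[
\sum_{|\mu_j-\mu|\le1}|\phi_j(x)|^2\le C(1+\mu)^{n-1},\qquad x\in\Omega,\quad\mu\ge0.
\]
\end{lemma}

\begin{proof}
Let $\mu$ be large, and let $\phi$ be a unit vector in the span of these $\phi_j$. We must show that $|\phi(x)|^2\le C\mu^{n-1}$. Both $F=(\Delta+\mu^2\rho)\phi$ and $\nabla\phi$ are $O(\mu)$ in $L^2$. For real smooth $m$, integration by parts gives
\begin{multline*}
2\int\nabla^2m(\nabla\phi,\nabla\bar\phi)-\frac12\int\Delta^2m\,|\phi|^2+\mu^2\int\nabla m\cdot\nabla\rho\,|\phi|^2\\
=\int_{\bo}\partial_\nu m\,|\partial_\nu\phi|^2-\Re\int F\,(2\nabla m\cdot\nabla\bar\phi+\Delta m\,\bar\phi),
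\end{multline*}
where $\nabla\rho$ includes a measure on $\Gamma$. Choose $m$ supported near $\Gamma$, with $\partial_\nu m$ of the same sign as the jump of $\rho$. This gives $\|\phi\|_{L^2(\Gamma)}\le C$. A choice supported near $\bo$ gives $\|\partial_\nu\phi\|_{L^2(\bo)}\le C\mu$.

Let $B_R$ be the part of $\Omega$ within distance $R$ of $x$, and put $M=\sup_{R\ge R_0/\mu}R^{-1}\int_{B_R}|\phi|^2$. Take $m=(|\cdot-x|^2+R^2)^{1/2}$ with $R_0/\mu\le R\le1$. Then $|\nabla m|\le1$, $\nabla^2m\ge R^2m^{-3}$, and $|\Delta^2m|\le Cm^{-3}$. The identity and the two trace bounds give
\[
R^{-1}\int_{B_{2R}}|\nabla\phi|^2\le C\mu^2+CMR^{-2}.
\]
Testing the equation against $\bar\phi$ times a cutoff to $B_{2R}$, we get $M\le C+CMR_0^{-2}$. So $M\le C$ if $R_0$ is large.

This also applies to $\tilde\phi=e^{A/\mu^2}\phi$, which lies in the same span and has bounded norm. The Gaussian upper bound for the heat kernel yields
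\[
|\phi(x)|^2\le C\mu^n\int e^{-\mu^2|x-x'|^2/C}|\tilde\phi(x')|^2dx'\le C\mu^{n-1}.
\]
For bounded $\mu$ the heat kernel bound alone suffices.
\end{proof}

The next lemma follows the argument of Sogge and Zelditch \cite{SZ}.

\begin{lemma}\label{Lcluster}
Let $\zeta_*$ satisfy the conclusion of Lemma~\ref{Lrays}. Let $K\subset\Omega\setminus\Gamma$ be compact, and let $\eta>0$. There are $T_0$ and a compact null set $Z\subset K$ with this property. For every open $U\supset Z$, for all speeds near $\zeta_*$ and all large $\mu$,
\[
\sum_{|\mu_j-\mu|\le1/T_0}|\phi_j(x)|^2\le\eta\mu^{n-1},\qquad x\in K\setminus U.
\]
\end{lemma}

\begin{proof}
Fix $t_0>0$, small compared with the injectivity radius and the distance from $K$ to $\Gamma\cup\bo$. Let $\theta$ be a real Schwartz function with $\theta(0)=1$ and $\operatorname{supp}\hat\theta\subset(-t_0,t_0)$. Put $\Psi=\theta(\sqrt A-\mu)\delta_x$. For a unit vector $\phi$ in the span of the $\phi_j$ above, Lemma~\ref{Lweyl} gives
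\[
|\phi(x)-(\phi,\Psi)|\le CT_0^{-1}\mu^{(n-1)/2}.
\]
Insert a smooth cutoff $q(\xi/|\xi|)$ in the short time parametrix for $\Psi$, and call the result $\Psi_q$. Then $\Psi=\Psi_q+\Psi_{1-q}+o(\mu^{(n-1)/2})$ in $L^2$. As in \cite{SZ},
\[
\|\Psi_q\|^2\le C\mu^{n-1}\big(\|q\|^2_{L^2(S^{n-1})}+o(1)\big),
\]
and $\Psi_q$ is microlocalized on the geodesics from $x$ with directions in $\operatorname{supp}q$, at times $|t|\le t_0$.

Let $N$ be an integer and $\delta>0$. Let $Z$ be the set of $x\in K$ at which the directions that are not $(3N+2)t_0$-simple for $\zeta_*$ have measure at least $\delta$. It is compact and null. For $x\notin Z$, choose $0\le q\le1$ supported in simple directions, with $\|1-q\|^2_{L^2}<\delta$. The same $q$ works for nearby $x$ and nearby speeds, so finitely many suffice for $K\setminus U$.

By geometric optics at transversal, non-critical collisions \cite[Section~4]{SU2}, $e^{-it\sqrt A}\Psi_q$ is microlocalized on the corresponding paths, up to $o(\mu^{(n-1)/2})$. None of these paths returns to $x$. Therefore the vectors $e^{-3ikt_0\sqrt A}\Psi_q$, $0\le k<N$, have mutual inner products $o(\mu^{n-1})$. On the other hand, $e^{-it\sqrt A}\phi=e^{-it\mu}\phi+O(t/T_0)$. Bessel's inequality gives
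\[
|\phi(x)|\le C\mu^{(n-1)/2}\big(N^{-1/2}+N/T_0+\delta^{1/2}+o(1)\big),
\]
with $C$ independent of $N,T_0,\delta$. Choose $N$ and $\delta$, and then $T_0$.
\end{proof}

\subsection{Gaussian matrices}
We recall the main theorem of \cite[\S2.1]{BBH}. Let $H=H_0+\sum g_kH_k$, with self-adjoint $d\times d$ matrices $H_k$. Let $H_{\rm free}=H_0\otimes1+\sum H_k\otimes s_k$, where $(s_k)$ is a free semicircular family. With sums not including $H_0$, put
\[
\sigma^2=\Big\|\sum H_k^2\Big\|,\qquad v=\sup_{|\alpha|=1}\Big\|\sum\alpha_kH_k\Big\|_{HS}.
\]
Then, with probability at least $1-e^{-t^2}$, the spectrum of $H$ lies within distance $C(\sqrt{v\sigma}\,(\log d)^{3/4}+vt)$ of that of $H_{\rm free}$. Here $C$ is universal. We need the following consequence.

\begin{lemma}\label{Lmatrix}
Let $X=\sum g_kX_k:\mathbf C^d\to\mathbf C^{d'}$. Suppose that
\[
a^2\le\sum X_k^*X_k\le C_0a^2,\qquad\sum X_kX_k^*\le\frac{a^2}4,\qquad\Big\|\sum\alpha_kX_k\Big\|_{HS}\le\delta a|\alpha|
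\]
for all complex $\alpha$. If $\delta\log^{3/2}(d+d')$ is small enough in terms of $C_0$, then with probability at least $1-e^{-1/\delta}$ we have $|Xy|\ge a|y|/4$ for all $y$.
\end{lemma}

\begin{proof}
On the full Fock space, $s_k=l_k+l_k^*$ with $l_k^*l_j=\delta_{kj}$. The operator $\sum X_k\otimes l_k$ is bounded below by $a$, and $\sum X_k\otimes l_k^*$ has norm at most $a/2$. So $X_{\rm free}$ is bounded below by $a/2$.

Let $H=\left(\begin{smallmatrix}a&X^*\\X&0\end{smallmatrix}\right)$. A number $\tau\ne0$ is in its spectrum exactly when $\tau(\tau-a)$ is in that of $X^*X$, and likewise for the free model. Thus $H_{\rm free}$ has no spectrum in $(0,1.2a)$. If $X^*X$ has an eigenvalue below $a^2/16$, then $H$ has one in $[a,1.06a]$. Apply the theorem with $t=\delta^{-1/2}$.
\end{proof}

\section{Geometric optics}

\subsection{Propagation of smallness}
Fix a realization of the speed. A family $v=v_\lambda$ of solutions of $\rho v_{tt}=\Delta v$ in $\R\times\Omega$ is \emph{admissible} if
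\[
\sup_t\sum_{|\alpha|\le2}\|(h\partial_x)^\alpha v(t)\|_{L^2(\Omega)}\le C,
\]
and its spectrum with respect to $D$ lies in $[\lambda-W,\lambda+W]$. With $\Sigma=(0,T)\times\bo$, put
\[
\cM(v)=\|v\|_{L^2(\Sigma)}+\|\partial_\nu v\|_{H^{-1}(\Sigma)}.
\]
We say that $v$ is \emph{small} at a covector over $\R\times\Omega_i$ if $\|Bv\|_{L^2}=O(h^{s-n-1})$ for some semiclassical cutoff $B$ elliptic there. Smallness of the Cauchy data $(v,h\partial_\nu v)$ at a covector of $\R\times\partial\Omega_i$ is defined in the same way. We say that $v$ is \emph{tangentially small} there if this bound holds for $v$ and $h\partial_{x^n}v$ in a collar of $\partial\Omega_i$, with a tangential cutoff in boundary normal coordinates $(x',x^n)$.

\begin{lemma}\label{Lprop}
Let $v$ be admissible.

\emph{(a)} It is small at all non-characteristic interior covectors, and smallness propagates along bicharacteristics in $\Omega_i$.

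\emph{(b)} At a boundary covector that is hyperbolic for $\Omega_i$, the following are equivalent: the Cauchy data are small; $v$ is tangentially small; $v$ is small on both bicharacteristics in $\Omega_i$ over that covector.
\end{lemma}

\begin{proof}
This is a semiclassical form of results of Bony \cite{Bo} and Sabl\'e-Tougeron \cite{ST}. For smooth $\rho$ it follows from the elliptic estimate, the propagation estimate \cite[Appendix~E]{DZ}, and the energy estimate for the Cauchy problem in $x^n$ in the hyperbolic region \cite[Ch.~XXIV]{Ho}. With $P=h^2(\rho\partial_t^2-\Delta)$, each of these has the form
\[
\|B_1w\|\le C\|B_0w\|+Ch^{-1}\|B_2Pw\|+Ch\|w\|_{H^1_h}.
\]
The $B_j$ are cutoffs, tangential near the boundary. Here $B_0w$ is the assumed information, $B_1w$ is the conclusion, and $B_2$ covers the region in between. With this first order remainder, the estimates need only $k_0$ derivatives of $\rho$.

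Apply them to $w=B_3v$, where $B_3=1$ near the microsupports of the other cutoffs. Locally, $\rho$ is the sum of a function with frequencies at most $\delta/h$ and a remainder $O(h^{s-n})$. If $\delta$ is small compared with the gap between the microsupports of $B_2$ and $1-B_3$, then
\[
B_2PB_3v=-B_2P(1-B_3)v=O(h^{s-n}).
\]
Thus $B_3v=O(h^{r-1})$ and $B_0v=O(h^r)$ imply $B_1v=O(h^r)$, provided $r\le s-n-1$. The assertions are local and hold trivially for $r\le-1$. They follow for $r=s-n-1$ by induction.
\end{proof}

Suppose that $\cM(v)=O(h^{s-1/2})$, and take a tree of total length less than $L$. The Cauchy data are small at its endpoints on $\bo$. They are continuous across $\Gamma$. Applying Lemma~\ref{Lprop} from the leaves to the root, we obtain:
\begin{equation}\label{small}
\parbox{.85\textwidth}{for $L\le t\le T-L$, $v$ is small on every chord of the tree, and tangentially small at every endpoint.}
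\end{equation}

\subsection{Families of trees}
For the rest of this section and the next, fix $\zeta_*$ satisfying \eqref{H} and the conclusion of Lemma~\ref{Lrays}.

Given $x_0\in\bar\Omega_i$, take a tree as in \eqref{H} and a small hypersurface $S$ through $x_0$ transversal to the root. The nearby geodesics are parametrized by the points $z$ of a ball $\cO\subset T^*S$. Take $\cO$ small, and then a small neighborhood $V$ of $x_0$ in $\bar\Omega_i$. For all speeds near $\zeta_*$, the following hold:
\begin{itemize}
\item each $z$ in the double of $\cO$ gives the root of a tree;
\item this tree comes near $V$ within $\bar\Omega_i$ only along one short arc of its root;
\item at each $x\in\bar V$, the directions whose geodesics belong to $\cO$ have measure at least $\kappa>0$.
\end{itemize}
Finitely many such $V$ cover all the $\bar\Omega_i$. From now on $\cO$ is the disjoint union of the corresponding balls.

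\begin{lemma}\label{Lselect}
Let $Z\subset\Omega\setminus\Gamma$ be a compact null set, and let $\eta>0$. There are an open $U\supset Z$ and a set $\cO_*\subset\cO$ such that the following holds for all speeds near $\zeta_*$. Each tree with $z\in\cO_*$ has length at most $\eta$ in a fixed neighborhood of $\bar U$. For each $V$ and each $x\in V$, the directions whose geodesics belong to the corresponding part of $\cO_*$ have measure at least $\kappa/2$.
\end{lemma}

\begin{proof}
Work first with $\zeta_*$, and fix $x\in\bar V$. The roots through $x$ form a Lagrangian family, and so do the corresponding chords in each position of the tree. Focal points of such a family are isolated on each geodesic. So the map from (direction, time) to position has nonzero Jacobian almost everywhere. By Fubini's theorem, almost every one of these trees has length zero in $Z$.

Let $\cO_\delta$ be the set of $z$ whose tree has length less than $\eta/2$ in the closed $\delta$-neighborhood of $Z$. These sets are open and increase as $\delta\downarrow0$. For small $\delta$, the set $\cO_\delta$ contains the geodesics of a compact set of directions at $x$ of measure greater than $2\kappa/3$. This persists for nearby points and speeds. By compactness, one $\delta$ works for all $x$. Take $\cO_*=\cO_\delta$, and let $U$ be the open $\delta/4$-neighborhood of $Z$.
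\end{proof}

Let $\mathcal I$ be a maximal $\lambda^{-1/2}$-separated subset of $\cO_*$. The constants in the rest of this section do not depend on $\cO_*$.

\subsection{Gaussian beams}
Suppose that $\zeta^\flat$ is near $\zeta_*$. For $z\in\mathcal I$ and $|\mu-\lambda|\le3W$, we construct an approximate solution $b_z(x;\mu)$ of $(\Delta+\mu^2\rho^\flat)b=0$ along the tree $z$ of the speed $\zeta^\flat$. On each chord it is a Gaussian beam \cite{R,KKL}
\[
\lambda^{(n-1)/4}e^{i\mu\varphi}\big(a_0+\mu^{-1}a_1+\dots+\mu^{-N}a_N\big),
\]
restricted to the component containing that chord. Here $\Im\varphi$ is comparable to the squared distance to the chord.

Start on the root, with $a_0\ne0$. At an endpoint on $\Gamma$, give the two beams on the other side the same phase on $\Gamma$ as the beam already constructed. Choose their amplitudes so that their sum has the same Cauchy data as that beam. At each order this is a $2\times2$ linear system. It is invertible, because the two phases have opposite nonzero normal derivatives at the endpoint. Continue until all the leaves reach $\bo$.

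If the order of the beams is large in terms of $n$, then $(\Delta+\mu^2\rho^\flat)b_z$ in each $\Omega_i$, and the jumps of $b_z$ and $\partial_\nu b_z$ across $\Gamma$, are $O(h^{3n})$. The Taylor coefficients of the phases and amplitudes solve ordinary differential equations along the chords, and depend continuously on $\zeta^\flat$. By \eqref{bern}, each derivative beyond a fixed high order costs at most $\lambda^{3/4}$. By non-stationary phase, the beams and their errors are therefore microlocalized on the tree modulo $O(h^\infty)$.

Cut the chords into a bounded number of short arcs by a partition of unity. On each arc, $b_z$, $h\nabla b_z$ and $\partial_\mu b_z$ are bounded by
\[
m_z(x)=C\lambda^{(n-1)/4}e^{-\lambda d_z(x)^2/C},
\]
where $d_z$ is the distance to the arc. Let $\omega_z(x)\in S^{n-1}$ be the direction of the arc at the point nearest to $x$. On a transversal hypersurface, the position and momentum of the arc are a bi-Lipschitz function of $z$. Counting the points of $\mathcal I$ gives
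\begin{equation}\label{count}
\sum_zm_z(x)^2\le C\lambda^{n-1},\qquad\sum_{\omega_z(x)\in E}m_z(x)^2\le C\lambda^{(n-1)/2}
\end{equation}
for every spherical cap $E$ of radius $\lambda^{-1/2}$.

On such a hypersurface the beams are Gaussian packets, with inner products $O((1+\lambda^{1/2}|z-z'|)^{-2n})$. By Schur's test, $\sum\alpha_zb_z$ has norm at most $C|\alpha|$ there, and in particular in $L^2(\bo)$. Integrating over a family of transversal hypersurfaces, we obtain
\begin{equation}\label{bessel}
\Big\|\sum_z\alpha_zb_z\Big\|^2_{L^2(E)}\le Cr|\alpha|^2
\end{equation}
in each of the following cases:
\begin{itemize}
\item $E=\Omega$ and $r=1$;
\item $E$ is a ball of radius $r$;
\item $E$ is the $r$-neighborhood of $\Gamma\cup\bo$ in $\Omega$;
\item $E=U$ and $r=\eta$ are as in Lemma~\ref{Lselect}, and $\lambda$ is large.
\end{itemize}
In the last case, only the beams centered near $\bar U$ contribute on each hypersurface. The same bounds hold for $h\nabla b_z$ and $\partial_\mu b_z$.

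\subsection{The single scattering identity}
We regard functions of $\mu$ as Fourier multipliers in time. It is understood that they are multiplied by a smooth cutoff in $(\mu-\lambda)/W$, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. Let $L\ge1$ exceed the lengths of all our trees and $1+\sup|\Re\varphi|$. For $T\ge20L$, put
\[
J=[3L,T-3L],\qquad J_+=[2L,T-2L],\qquad J_-=[4L,T-4L].
\]
Each multiplier $p(D)$ used below has a kernel that is $O((h/|t|)^\infty)$ for $|t|\ge L$. So for polynomially bounded $w$, Plancherel's theorem gives
\begin{equation}\label{mult}
\|p(D)w\|_{L^2(J)}\le\sup_\mu\|p(\mu)\|\,\|w\|_{L^2(J_+)}+O(h^\infty),
\end{equation}
also for operator valued $p$. Let $\mathcal L=L^2(J)^{\mathcal I}$. For a function $q(x)$, define
\[
X(q)w=\Big(\int_\Omega q\,\rho^\flat\,\overline{b_z}(x;D)\,w(\cdot,x)\,dx\Big)_{z\in\mathcal I}\in\mathcal L.
\]
By \eqref{bessel} and \eqref{mult},
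\begin{equation}\label{Xcrude}
\|X(q)w\|\le C\|q\|_{L^\infty}\big(\|w\|_{L^2(J_+\times\Omega)}+O(h^\infty)\big).
\end{equation}

\begin{lemma}\label{Lident}
There is $\eps_0>0$ such that the following holds for $\eps\le\eps_0$ and $\zeta$ near $\zeta_*$. If $v$ is admissible and $\cM(v)=O(h^{s-1/2})$, then
\[
\|X(\zeta^\sharp)v\|\le Ch\,\cM(v)+O(h^{s+1}).
\]
\end{lemma}

\begin{proof}
Let $\hat v$ be the Fourier transform of $v$ in time. Green's formula gives
\[
\mu^2\int_\Omega(\rho-\rho^\flat)\hat v\,\bar b_z=-\sum_i\int_{\Omega_i}\hat v\,\overline{(\Delta+\mu^2\rho^\flat)b_z}-\sum_i\int_{\partial\Omega_i}\big(\partial_\nu\hat v\,\bar b_z-\hat v\,\partial_\nu\bar b_z\big).
\]
Divide by $\mu^2$, return to the time variable, restrict to $J$, and use \eqref{split}. The remainder $O(h^{4s/3})$ is harmless by \eqref{Xcrude}.

Consider the terms on $\bo$. For a unit vector $G\in\mathcal L$, the trace of $\sum b_z(D)G_z$ is $O(\lambda)$ in $H^1(\Sigma)$, and its normal derivative is $O(\lambda)$ in $L^2(\Sigma)$. Both are negligible for $t\notin J_+$. So these terms contribute at most $Ch\cM(v)$.

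There remain the interior error, the jumps on $\Gamma$, and $X(\zeta^m)v$. For fixed $z$ and $t\in J$, each is the pairing of $v$, or of its Cauchy data on $\Gamma$, with a function of $L^2$ norm $O(h^{3n-1})$. Multiplication by $\zeta^m$ changes semiclassical frequencies by at most $\eps$. Hence this function is microlocalized at times in $J_+$ and within $C\eps$ of the tree, in the tangential sense near the endpoints.

If $\eps_0$ is small, all characteristic covectors in that region, and all its boundary covectors, belong to trees of the true speed with parameters in the double of $\cO$. By \eqref{small} and Lemma~\ref{Lprop}(a), $v$ is small there. So each pairing is $O(h^{s+2n-2})$. There are $O(\lambda^{n-1})$ values of $z$, and the norm in $\mathcal L$ is $O(h^{s+3(n-1)/2})=O(h^{s+1})$.
\end{proof}

\section{The scattered wave cannot vanish}

In this section $\phi_j$ and $\mu_j$ refer to the speed $\zeta^\flat$. Let $Y$ be the space of waves
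\[
y=\sum_{|\mu_j-\lambda|\le2W}y_je^{-i\mu_jt}\phi_j,\qquad\|y\|^2=\sum|y_j|^2.
\]
Both $Y$ and the beams are independent of $\zeta^\sharp$. So, conditionally on $\zeta^\flat$,
\[
X(\zeta^\sharp)=\sum_{\eps\lambda<|k|\le\lambda^2}g_kX_k,\qquad X_k=\sigma_kX(e_k):Y\to\mathcal L,
\]
is a Gaussian matrix.

\begin{proposition}\label{Pscat}
One can choose $\eps\le\eps_0$, $T$, $\cO_*$, a neighborhood $\cN$ of $\zeta_*$, and $C$ with the following property. If $\zeta^\flat\in\cN$ and $\lambda$ is large, then
\begin{equation}\label{lower}
\|X(\zeta^\sharp)y\|\ge C^{-1}\lambda^{-s-1/2}\|y\|\quad\text{for all }y\in Y,
\end{equation}
with conditional probability at least $1-\exp(-\lambda^{1/60}/C)$.
\end{proposition}

\begin{proof}
We verify the three hypotheses of Lemma~\ref{Lmatrix}. In Steps 1 and 2 the constants do not depend on $T$, $\eta$ or $\cO_*$.

\smallskip
\emph{Step 1. The operator $\sum X_k^*X_k$.}
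Let $\|y\|=1$. Define $\Phi:\T\to\mathcal L$ by $\Phi(x)=(\rho^\flat\,\overline{b_z}(x;D)y(\cdot,x))_z$ in $\Omega$, and by zero elsewhere. Then $X_ky=\sigma_k\Phi_k$, where $\Phi_k=\int\Phi e_k$. By \eqref{count} and \eqref{mult},
\begin{equation}\label{Phiup}
\int\|\Phi\|^2+h^2\int_{\Omega\setminus\Gamma}\|\nabla\Phi\|^2\le CT\lambda^{n-1}.
\end{equation}

For a lower bound, let $x\in V$, and keep only the indices $z$ of the family associated with $V$. For these, only the root contributes at $x$, and
\[
b_z(x;\mu)=e^{i(\mu-\lambda)\Re\varphi_z(x)}\big(b_z(x;\lambda)+O(W\lambda^{-1}m_z(x))\big).
\]
The exponential acts as a time shift by less than $L$, up to a unimodular constant. By Lemma~\ref{Lselect} and the maximality of $\mathcal I$, at least $C^{-1}\lambda^{(n-1)/2}$ of these roots pass within $C\lambda^{-1/2}$ of $x$. So $\sum|b_z(x;\lambda)|^2\ge C^{-1}\lambda^{n-1}$, and
\[
\|\Phi(x)\|^2\ge C^{-1}\lambda^{n-1}\int_{J_-}|y(t,x)|^2dt-o(\lambda^{n-1})\int_{J_+}|y(t,x)|^2dt-O(h^\infty).
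\]
Integrating in $x$ and using conservation of the $L^2$ norm, we get
\begin{equation}\label{Philow}
\sum_k\|\Phi_k\|^2\ge C^{-1}T\lambda^{n-1}.
\end{equation}

Next we discard the low and the high $k$. Let $r=(\eps\lambda)^{-1}$, and let $\theta_r=r^{-n}\theta(\cdot/r)$, where $\theta\ge0$ is smooth, even, has integral $1$ and is supported in the unit ball. Then $\hat\theta_r(k)\ge1/2$ for $|k|\le\eps\lambda$. The dual of \eqref{bessel} for a ball gives
\[
\|\Phi*\theta_r(x)\|^2\le Cr\|\theta_r(x-\cdot)y\|^2_{L^2(J_+\times\Omega)}+O(h^\infty).
\]
Hence
\[
\sum_{|k|\le\eps\lambda}\|\Phi_k\|^2\le Cr^{1-n}T=C\eps^{n-1}T\lambda^{n-1}.
\]
Extension by zero is bounded on $H^{1/4}(\Omega_i)$. By \eqref{Phiup} and interpolation,
\[
\sum_{|k|>R\lambda}\|\Phi_k\|^2\le CR^{-1/2}T\lambda^{n-1}.
\]
Fix $\eps$ small and $R$ large, so that at least half of the lower bound \eqref{Philow} remains in $\eps\lambda<|k|\le R\lambda$. Using \eqref{model}, we conclude that
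\begin{equation}\label{step1}
a^2\le\sum X_k^*X_k\le C_0a^2,\qquad a^2=a_*T\lambda^{-2s-1},
\end{equation}
with constants $a_*,C_0>0$.

\smallskip
\emph{Step 2. The operator $\sum X_kX_k^*$.}
Given $\eta>0$, let $K$ be the set of points of $\Omega$ at distance at least $\eta$ from $\Gamma\cup\bo$. Take $T_0$ and $Z$ from Lemma~\ref{Lcluster}, and then $U$ and $\cO_*$ from Lemma~\ref{Lselect}. Put $T=\max(T_0,20L)$, and take $\cN$ so small that both lemmas apply.

For $G\in\mathcal L$, put
\[
w(x;\mu)=\sum_z\hat G_z(\mu)b_z(x;\mu),\qquad\hat G_z(\mu)=\int_Je^{i\mu t}G_z(t)\,dt.
\]
The $j$-th coordinate of $X_k^*G$ is $\sigma_k\int e_k\rho^\flat\phi_jw(\cdot;\mu_j)\,dx$. Parseval's identity in $k$ gives
\[
\sum_k\|X_k^*G\|^2\le C\lambda^{-2s-n}\int_\Omega\sum_j|\phi_j(x)|^2|w(x;\mu_j)|^2dx.
\]
Cover $[\lambda-2W,\lambda+2W]$ by non-overlapping intervals $I$ of length $1/T$. On each of them,
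\[
\sup_I|w|^2\le C\int_I\big(T|w|^2+T^{-1}|\partial_\mu w|^2\big)d\mu.
\]
On $K\setminus U$ we have $\sum_{\mu_j\in I}|\phi_j|^2\le C\eta\lambda^{n-1}$, by Lemma~\ref{Lcluster}. On the rest of $\Omega$ this sum is at most $C\lambda^{n-1}$, by Lemma~\ref{Lweyl}, but there \eqref{bessel} holds with $r=\eta$. Since $\|\partial_\mu\hat G\|\le T\|\hat G\|$, Plancherel's theorem yields
\[
\sum_k\|X_k^*G\|^2\le C\eta\,T\lambda^{-2s-1}\|G\|^2.
\]
Choose $\eta$ with $C\eta\le a_*/4$. Then $\sum X_kX_k^*\le a^2/4$. All the parameters are now fixed.

\smallskip
\emph{Step 3. The Hilbert--Schmidt norm.}
We have $\sum\alpha_kX_k=X(q)$, where $q$ has frequencies $|k|>\eps\lambda$ and $\|q\|_{L^2(\T)}\le C\lambda^{-s-n/2}|\alpha|$. We claim that for each unit interval $I$ in the spectral window,
\begin{equation}\label{HS}
\sum_{\mu_j\in I}\sum_z\Big|\int q\,\rho^\flat\phi_j\,\overline{b_z}(\cdot;\mu_j)\Big|^2\le C\lambda^{n-1-1/12}\|q\|^2.
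\end{equation}

Take a partition of unity $\sum\chi_Q^2=1$ adapted to cubes $Q$ of side $r=\lambda^{-2/3}$, with centers $x_Q$. By \eqref{bessel} and Lemma~\ref{Lweyl}, the cubes meeting $\Gamma\cup\bo$ together contribute at most
\[
Cr\sum_{\mu_j\in I}\|q\phi_j\|^2\le Cr\lambda^{n-1}\|q\|^2.
\]

Consider the other cubes. By the Sobolev inequality on $I$, we may replace $b_z(\cdot;\mu_j)$ by $\beta_z$, one arc of $b_z(\cdot;\mu)$ or of $\partial_\mu b_z(\cdot;\mu)$, at a fixed $\mu\in I$. By duality, it suffices to bound $\sum_zN_z^2$, where
\[
N_z=\sup_\phi\Big|\sum_Q\int(\chi_Q\phi)(\chi_Qq)\,\rho^\flat\bar\beta_z\Big|
\]
and $\phi$ runs over the unit vectors in the span of the $\phi_j$ with $\mu_j\in I$.

Put $\mu_Q=\mu\rho^\flat(x_Q)^{1/2}$ and $S_Q=\{\xi:\,||\xi|-\mu_Q|\le\lambda^{5/6}\}$. We have
\[
\sum_Q\|(\Delta+\mu_Q^2)\chi_Q\phi\|^2\le C(\lambda/r+\lambda^2r+r^{-2})^2\le C\lambda^{10/3}.
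\]
Outside $S_Q$ the symbol of $\Delta+\mu_Q^2$ is at least $C^{-1}\lambda^{11/6}$ in absolute value. So the parts of the functions $\widehat{\chi_Q\phi}$ outside the sets $S_Q$ have total squared norm $O(\lambda^{-1/3})$.

On $Q$, the function $\rho^\flat\beta_z$ differs from a constant multiple of $e^{i\mu_Q\omega_z(x_Q)\cdot x}$ by $O(r\lambda^{1/2}m_z(x_Q))=O(\lambda^{-1/6}m_z(x_Q))$. Plancherel's theorem and the Cauchy--Schwarz inequality in $Q$ now give
\[
N_z^2\le C\sum_Qm_z(x_Q)^2\Big(\lambda^{-1/3}\|\chi_Qq\|^2+\int_{\mu_Q\omega_z(x_Q)-\xi\in S_Q}|\widehat{\chi_Qq}(\xi)|^2d\xi\Big).
\]
Since $q$ has no low frequencies, the region $|\xi|<\eps\lambda/2$ contributes $O(h^\infty)\|q\|^2$. For any other $\xi$, the condition $\mu_Q\omega-\xi\in S_Q$ confines $\omega\cdot\xi/|\xi|$ to an interval of length $C\lambda^{-1/6}$. Those $\omega$ are covered by $C\lambda^{(n-1)/2-1/12}$ caps of radius $\lambda^{-1/2}$. Summing over $z$ by \eqref{count}, and then over $Q$, proves \eqref{HS}.

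Sum \eqref{HS} over the $O(W)$ intervals $I$, and multiply by $|J|$. As $1/12-1/20=1/30$, we obtain
\[
\Big\|\sum\alpha_kX_k\Big\|_{HS}^2\le C\lambda^{-1/30}a^2|\alpha|^2.
\]

\smallskip
Finally, $\dim Y\le C\lambda^n$, and the ranges of the $X_k$ span a space of dimension at most $C\lambda^{3n}$. Lemma~\ref{Lmatrix} applies with $\delta=C\lambda^{-1/60}$.
\end{proof}

\section{Proof of the main result}

\begin{proposition}\label{Pmain}
For almost every $\zeta$ satisfying \eqref{H}, there are $T$ and an interval $J\subset(0,T)$ with the following property. If $v$ is admissible along a sequence $\lambda\to\infty$, and $\cM(v)=o(h^{s-1/2})$, then $\|v\|_{L^2(J\times\Omega)}\to0$.
\end{proposition}

\begin{proof}
Each $\zeta_*$ satisfying \eqref{H} and the conclusion of Lemma~\ref{Lrays} has an open neighborhood $\cN$ in which Lemma~\ref{Lident} and Proposition~\ref{Pscat} apply. Countably many of these neighborhoods cover all such $\zeta_*$. For each of them, the Borel--Cantelli lemma shows that almost surely, for all large $\lambda=\lambda_\ell$, either $\zeta^\flat\notin\cN$ or \eqref{lower} holds. If $\zeta\in\cN$, then $\zeta^\flat\in\cN$ for large $\lambda$. So we may assume \eqref{lower}.

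Let $E(t)$ be the harmonic extension to $\Omega$ of $v(t)|_{\bo}$. Then $E=O(h^{s-1/2})$ in $L^2((0,T)\times\Omega)$. By the localization in frequency, $E_{tt}=O(h^{s-5/2})$ on $(1,T-1)$. The function $v-E$ vanishes on $\bo$, and by \eqref{split},
\[
(\rho^\flat\partial_t^2-\Delta)(v-E)=(\rho^\flat-\rho)v_{tt}-\rho^\flat E_{tt}=O(h^{s/2})
\]
in $L^2((1,T-1)\times\Omega)$. By Duhamel's formula, $v$ is within $O(h^{s/2})$ there of an exact Dirichlet solution for $\rho^\flat$. Apply a smooth cutoff in $(D-\lambda)/W$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. It leaves $v$ unchanged. We obtain $y\in Y$ with
\[
\|v-y\|_{L^2(J_+\times\Omega)}=O(h^{s/2}).
\]
By \eqref{Xcrude} and \eqref{split}, $X(\zeta^\sharp)(v-y)=O(h^{3s/2-n})$. Now \eqref{lower} and Lemma~\ref{Lident} give
\[
h^{s+1/2}\|y\|\le Ch\,\cM(v)+O(h^{s+1})=o(h^{s+1/2}).
\]
Thus $\|y\|\to0$, and the claim follows.
\end{proof}

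\begin{proof}[Proof of Theorem~\ref{T1}]
We prove the theorem with $T+2$ in place of $T$. Let $\psi\in C_0^\infty(-1,1)$ be nonnegative and equal to $1$ on $[-2/3,2/3]$. Put $\psi_\ell(\mu)=\psi((\mu-\lambda)/W)$ with $\lambda=\lambda_\ell$. By the choice of $\lambda_\ell$, we have $\sum\psi_\ell(\mu)^2\asymp1$ for large $\mu$. For $f\in L^2(\cK)$, put
\[
f_\ell=\psi_\ell(\sqrt A)f,\qquad v=e^{-it\sqrt A}f_\ell=2\psi_\ell(D)u.
\]
There is $t_0>0$ such that $u$ vanishes near $\R^n\setminus\Omega$ for $|t|\le2t_0$. Let $g=\omega(t)\Lambda f$, where $\omega\in C_0^\infty(-2t_0,T+2)$ equals $1$ on $[-t_0,T+1]$. We claim that for every $N$,
\begin{equation}\label{window}
\|f_\ell\|\le C_N\lambda^{s-1/2}\|\psi_\ell(D)g\|_{L^2(\R\times\bo)}+C_N\lambda^{-N}\|f\|_{\cH^{-N}}.
\end{equation}

If not, there are sequences of $f$ and of $\ell\to\infty$ with
\[
\|f_\ell\|=1,\qquad\|\psi_\ell(D)g\|=o(h^{s-1/2}),\qquad\|f\|_{\cH^{-N}}=o(\lambda^N).
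\]
Then $v|_{\R\times\Omega}$ is admissible. Away from $t=0$, the kernel of $\psi_\ell(D)$ and all its derivatives decay faster than any power of $\lambda$ and of $t$. So $v=2\psi_\ell(D)g+O(h^\infty)$ on $\Sigma$, and the Cauchy data of $v$ at $t=0$ are $O(h^\infty)$ outside $\Omega$.

In the exterior, $v$ solves the Euclidean wave equation. The estimate of Lasiecka, Lions and Triggiani \cite{LLT}, together with finite speed of propagation, gives
\[
\sup_{0\le t\le T}\|v(t)\|_{L^2(\R^n\setminus\Omega)}+\|\partial_\nu v\|_{H^{-1}(\Sigma)}\le C\|v\|_{L^2(\Sigma)}+O(h^\infty)=o(h^{s-1/2}).
\]
By Proposition~\ref{Pmain}, $v\to0$ in $L^2(J\times\Omega)$ as well. This contradicts $\|v(t)\|=1$, and proves \eqref{window}.

Multiply \eqref{window} by $\lambda_\ell^r$, square, and sum. For large $N$,
\begin{equation}\label{compact}
\|f\|_{\cH^r}\le C\|\Lambda f\|_{H^{r+s-1/2}(0,T+2;L^2(\bo))}+C\|f\|_{\cH^{-N}}.
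\end{equation}

We remove the last term by the argument of \cite{BLR}. A subset of $L^2(\cK)$ that is bounded in $\cH^r$ is precompact in $\cH^{-N}$. Indeed, if $\hat\beta\in C_0^\infty$ is even and $\beta(0)=1$, then $\beta(\delta\sqrt A)$ maps it to a bounded set of $H^2$ functions with a common compact support. These operators tend to the identity in norm, from $\cH^r$ to $\cH^{-N}$, as $\delta\to0$.

So if \eqref{main} fails, there is a nonzero limit $f\in\cH^{-N}$ of elements of $L^2(\cK)$ with $\Lambda f=0$ on $(0,T+2)$. Inequality \eqref{window} passes to the limit, and shows that every such $f$ belongs to all the spaces $\cH^{r'}$. By finite speed of propagation, it is supported in $\cK$. These $f$ form a space that is finite dimensional, by \eqref{compact}. It is invariant under $A$, because $\Lambda Af=-\partial_t^2\Lambda f$. It therefore contains a nonzero compactly supported solution of $\Delta f+\mu^2\rho f=0$. This contradicts unique continuation for the Laplacian with a bounded potential, and \eqref{main} follows.

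To get \eqref{holder}, take $r=1/2-s$ and interpolate between $\cH^{1/2-s}$ and $\cH^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Translate time so that the data are known on $(-2,T+2)$. Let $\omega$ be supported there and equal to $1$ on $[-1,T+1]$. Put $v=\psi_\ell(D)u$. Then $v$ vanishes on $\bo$, and integrating once in time gives
\[
\cM(v)\le Ch\|\psi_\ell(D)(\omega\partial_\nu u)\|_{L^2},
\]
up to a remainder that is negligible as above. Proposition~\ref{Pmain} and conservation of the norm give
\[
\|v(0)\|\le C\lambda^{s-3/2}\|\psi_\ell(D)(\omega\partial_\nu u)\|_{L^2}
\]
up to such a remainder. The negative frequencies are treated by passing to $\bar u$. Summing in $\ell$ proves the theorem up to a compact term. The solutions with $\partial_\nu u=0$ on the observation interval form a finite dimensional space invariant under $\partial_t$. This space is trivial, since no eigenfunction has vanishing Cauchy data. So the compact term can be dropped.
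\end{proof}

\section{The loss is optimal}

\begin{proof}[Proof of Theorem~\ref{T3}]
Consider the Dirichlet problem first. We may take $T$ to be an integer. Choose $(x_0,\xi_0)$, from a fixed countable dense set, whose geodesic stays in the interior of $\cK$ for $|t|\le3T+6$. Choose a small rational $\eps$, and a small neighborhood $\cN$ of $\zeta$ from a countable base. There are countably many choices, so for the probabilistic step we may treat them as fixed. Let
\[
f_h=h^{-n/4}\chi(x)\,e^{i\xi_0\cdot x/h-|x-x_0|^2/2h},
\]
where $\chi$ is a cutoff to a small neighborhood of $x_0$. Then $\|f_h\|_{\cH_D^r}\ge C^{-1}\lambda^r$.

Let $u$ and $u^\flat$ be the solutions with data $(f_h,0)$ for $\rho$ and $\rho^\flat$. Let $u^m$ and $u^\sharp$ solve the equation for $\rho^\flat$, with zero data and sources $-\rho^\flat\zeta^mu^\flat_{tt}$ and $-\rho^\flat\zeta^\sharp u^\flat_{tt}$. All statements below are for $|t|\le T+1$. By \eqref{split} and the energy estimate, $u-u^\flat-u^m-u^\sharp$ is $O(h^{4s/3-3})$ in the energy norm.

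For $\rho^\flat$, the term $B_2P(1-B_3)$ in the proof of Lemma~\ref{Lprop} is $O(h^\infty)$, by \eqref{bern}. The iteration there can then be continued indefinitely, so interior propagation holds modulo $O(h^\infty)$. Hence $u^\flat$ is microlocalized on the geodesic through $(x_0,\pm\xi_0)$. The source of $u^m$ is microlocalized within $C\eps$ of it. For small $\eps$, both $u^\flat$ and $u^m$ are therefore $O(h^\infty)$ in the energy norm outside $\cK$.

The squared energy norm of $u^\sharp(t)$ is comparable to $\sum_j|Z_j|^2$, where
\[
Z_j=\int_0^te^{i\mu_jt'}\int_\Omega\zeta^\sharp u^\flat_{tt}(t')\,\phi_j\rho^\flat\,dx\,dt'
\]
(and the same sum with $\mu_j$ replaced by $-\mu_j$). Condition on $\zeta^\flat\in\cN$, and put $\lambda'=\lambda|\xi_0|\rho^\flat(x_0)^{-1/2}$. Parseval's identity in $k$, Lemma~\ref{Lweyl}, and the Sobolev inequality on unit intervals give, as in Step 2 above,
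\[
\mathbf E\sum_{\mu_j\le2\lambda'}|Z_j|^2\le C\lambda^{-2s-n}\lambda^{n-1}\sup_t\|u^\flat_{tt}\|^2\le C\lambda^{3-2s}.
\]
For $\mu_j>2\lambda'$, integrate by parts twice in $t'$. We have $\|(\partial_t^2+\lambda'^2)u^\flat_{tt}\|\le C\lambda^{7/2}$ and $\mathbf E|\zeta^\sharp(x)|^2\le C\lambda^{-2s}$. With Bessel's inequality in $j$, this gives
\[
\mathbf E\sum_{\mu_j>2\lambda'}|Z_j|^2\le C\lambda^{-2s}\big(\lambda^{-4}\lambda^7+\lambda^{-4}\lambda^6+\lambda^{-2}\lambda^4\big)\le C\lambda^{3-2s}.
\]
By Fatou's lemma, almost surely there is a subsequence along which the energy of $u$ outside $\cK$, integrated over $|t|\le T+1$, is $O(\lambda^{3-2s})$. The Rellich identity with a normal vector field supported near $\bo$ gives $\|\partial_\nu u\|_{L^2(\Sigma)}=O(\lambda^{3/2-s})$. This proves the first assertion.

For the second, apply the same argument to the Dirichlet problem in a ball so large that the waves do not reach its boundary. Since $c\ne1$ on $\bo$, that surface is one more interface, and Lemma~\ref{Lweyl} applies. The Rellich identity near $\bo$ now contains the jump of $\rho$ times $|u_t|^2$ on $\bo$. It gives $\|\partial_t\Lambda f_h\|_{L^2(\Sigma)}=O(\lambda^{3/2-s})$. As $\Lambda f_h=0$ at $t=0$, the same bound holds in $H^1(0,T;L^2(\bo))$, while $\|f_h\|_{\cH^r}\ge C^{-1}\lambda^r$.
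\end{proof}

\begin{thebibliography}{99}

\bibitem{BBH} A.~Bandeira, M.~Boedihardjo and R.~van Handel, Matrix concentration inequalities and free probability, \emph{Invent. Math.} 234 (2023); arXiv:2108.06312.

\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem{Be} M.~Bellassoued, Carleman estimates and distribution of resonances for the transparent obstacle and application to the stabilization, \emph{Asymptot. Anal.} 35 (2003).

\bibitem{Bo} J.-M.~Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).

\bibitem{BKL} R.~Bosi, Y.~Kurylev and M.~Lassas, Stability of the unique continuation for the wave operator via Tataru inequality and applications, arXiv:1506.04318.

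\bibitem{BDL} N.~Burq, B.~Dehman and J.~Le Rousseau, Measure propagation along a $C^0$-vector field and wave controllability on a rough compact manifold, arXiv:2306.01023.

\bibitem{BG} N.~Burq and P.~G\'erard, Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes, \emph{C. R. Acad. Sci. Paris} 325 (1997).

\bibitem{CZ} C.~Castro and E.~Zuazua, Concentration and lack of observability of waves in highly heterogeneous media, \emph{Arch. Ration. Mech. Anal.} 164 (2002).

\bibitem{DB} X.~L.~De\'an-Ben, A.~\"Ozbek, H.~L\'opez-Schier and D.~Razansky, Acoustic scattering mediated single detector optoacoustic tomography, \emph{Phys. Rev. Lett.} 123 (2019).

\bibitem{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical Theory of Scattering Resonances}, AMS, 2019.

\bibitem{EIMO} S.~Ervedoza, A.~Imba, A.~Mercado and A.~Osses, Observability of wave and plate equations with rough coefficients and interfaces: a multiplier approach, arXiv:2608.00912.

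\bibitem{FZ} F.~Fanelli and E.~Zuazua, Weak observability estimates for 1-D wave equations with rough coefficients, arXiv:1305.0530.

\bibitem{F} S.~Filippas, Quantitative unique continuation for wave operators with a jump discontinuity across an interface and applications to approximate control, arXiv:2210.04634.

\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{KKL} A.~Katchalov, Y.~Kurylev and M.~Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{LSW} D.~Lafontaine, E.~Spence and J.~Wunsch, For most frequencies, strong trapping has a weak effect in frequency-domain scattering, \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{LLT} I.~Lasiecka, J.-L.~Lions and R.~Triggiani, Non homogeneous boundary value problems for second order hyperbolic operators, \emph{J. Math. Pures Appl.} 65 (1986).

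\bibitem{LL} C.~Laurent and M.~L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{N} L.~V.~Nguyen, On singularities and instability of reconstruction in thermoacoustic tomography, arXiv:0911.5521.

\bibitem{PeV} B.~Perthame and L.~Vega, Morrey--Campanato estimates for Helmholtz equations, \emph{J. Funct. Anal.} 164 (1999).

\bibitem{PV} G.~Popov and G.~Vodev, Resonances near the real axis for transparent obstacles, \emph{Comm. Math. Phys.} 207 (1999).

\bibitem{R} J.~Ralston, Gaussian beams and the propagation of singularities, \emph{MAA Stud. Math.} 23 (1982).

\bibitem{ST} M.~Sabl\'e-Tougeron, R\'egularit\'e microlocale pour des probl\`emes aux limites non lin\'eaires, \emph{Ann. Inst. Fourier} 36 (1986).

\bibitem{Sj} J.~Sj\"ostrand, Eigenvalue distribution for non-self-adjoint operators with small multiplicative random perturbations, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).

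\bibitem{SZ} C.~Sogge and S.~Zelditch, Riemannian manifolds with maximal eigenfunction growth, \emph{Duke Math. J.} 114 (2002).

\bibitem{SU1} P.~Stefanov and G.~Uhlmann, Thermoacoustic tomography with variable sound speed, \emph{Inverse Problems} 25 (2009).

\bibitem{SU3} P.~Stefanov and G.~Uhlmann, Linearizing non-linear inverse problems and an application to inverse backscattering, \emph{J. Funct. Anal.} 256 (2009).

\bibitem{SU2} P.~Stefanov and G.~Uhlmann, Thermoacoustic tomography arising in brain imaging, \emph{Inverse Problems} 27 (2011); arXiv:1009.1687.

\bibitem{WTL} S.-H.~Wang, C.~Tao and X.-J.~Liu, \emph{Chinese Phys. B} 22 (2013), 074303.

\end{thebibliography}

\end{document}
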